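\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Deformations of holomorphic maps from a Deligne-Mostow ball quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that holomorphic maps between complex balls, equivariant under a cocompact lattice, can have moduli without factoring through a curve. For every $N\geq 3$, one fixed lattice in $PU(2,1)$ has a positive-dimensional family of Zariski dense representations in $PU(N,1)$, each with an equivariant holomorphic map $\B^2\to\B^N$ of generic rank two. The dimension of the family grows quadratically with $N$. For $N=3$ and $4$, the family contains a map to a ball quotient of finite volume.
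\end{abstract}

\maketitle

\section{Introduction}

A holomorphic map from a compact ball quotient $\Gamma\backslash\B^m$ to another ball quotient amounts to a representation $\rho:\Gamma\to PU(N,1)$ with discrete image and a $\rho$-equivariant holomorphic map $F:\B^m\to\B^N$. Many rigidity arguments for such maps make no use of discreteness, see~\cite{koziarzmok} for instance. This paper is concerned with the question of whether the pair $(\rho,F)$ can be deformed when $m\geq 2$.

There is one obvious source of deformations. Some ball quotients fiber over hyperbolic Riemann surfaces, by work of Livn\'e~\cite{livne} in dimension two and Deraux~\cite{deraux} in dimension three, and surface groups are flexible. The resulting maps $F$ have rank one.

For maps of rank at least two, the known results point to rigidity. A totally geodesic embedding remains totally geodesic under deformation, by theorems of Goldman-Millson~\cite{goldmanmillson} and Corlette~\cite{corlette} (see~\cite{klingler} for other target groups). Cao and Mok~\cite{caomok} proved that immersions between compact ball quotients are totally geodesic when $N<2m$. Maps that are not geodesic do exist. There are the maps between surfaces of Mostow~\cite{mostow} and Toledo~\cite{toledo}, and the map from a threefold onto a surface with which Deroin and March\'e~\cite{deroinmarche} answered a question of Siu~\cite{siu}. These come from forgetful maps between moduli spaces and form a short list, with monodromy defined over number fields. As far as we know, no continuous family of Zariski dense representations of a cocompact lattice, with equivariant holomorphic maps of rank at least two to a ball, has appeared in the literature.

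Theorem~\ref{thm:main} gives such families in every positive codimension, all with the same source. The source is a $16$-fold covering of the compact Deligne-Mostow surface with weights $(4,4,5,5,6)/12$. The families are parametrized by moduli spaces of parabolic bundles, and their dimension is at least about $3N^2/32$. Thus a single compact ball quotient has uncountably many essentially different maps of maximal rank to each $\B^N$, $N\geq 3$, none of them contained in a smaller ball. Most of them have transcendental monodromy.

The maps are hypergeometric integrals
$$
\int (t-x)^{-a}(t-y)^{-a}\,\varphi(t),
$$
where $\varphi$ is a holomorphic $1$-form with values in a unitary local system $V$ on a fixed punctured sphere. When $V$ has rank one, these are the integrals of Deligne and Mostow~\cite{dm}. In general, the operation on $V$ is the middle convolution of Katz~\cite{katz}, known for braid groups as the Long-Moody construction~\cite{long}. It carries a well-known Hermitian form, see~\cite{negami}. The idea of letting a period map vary with its coefficient system is also present in the work of Veech~\cite{veech} and Ghazouani-Pirio~\cite{gp} on flat tori, where the base is not compact.

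The difficulty lies in meeting three conditions at once. The local system $V$ must have moduli, the Hermitian form must have hyperbolic signature, and the local monodromy must have the finite orders prescribed by a compact ball quotient. We achieve this by passing to a covering before forgetting points. The covering creates a fourth fixed puncture, and it leaves enough ramification along the boundary for $V$ to have arbitrarily large rank.

Our maps contract some curves (Remark~\ref{rk:contract}). They therefore do not settle Siu's question on embeddings between compact ball quotients~\cite{siu}, nor the conjecture on convex cocompact representations discussed in~\cite{holder}.

\section{Review of Deligne-Mostow theory}

\subsection{The lattice}\label{sec:lattice}

Let $\mu=(4,4,5,5,6)/12$. We place the five weighted points at $X,Y,0,\infty,1$, in this order. Their moduli space is
$$
Q=\{(X,Y)\in(\P^1\setminus\{0,1,\infty\})^2 : X\neq Y\}.
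$$
Any two weights add up to less than one. The stable completion $Q_{st}$ is therefore the blow-up of $\P^1\times\P^1$ at $(0,0)$, $(\infty,\infty)$ and $(1,1)$. We call the exceptional curves $E_0$, $E_\infty$ and $E_1$. The curve $E_p$ corresponds to the collision of the two points of $\{0,1,\infty\}$ other than $p$.

The boundary curve $D$ where the $i$-th and $j$-th points collide receives the integer $d_D=(1-\mu_i-\mu_j)^{-1}$:
$$
\begin{array}{c|c|c|c|c|c}
D & X=Y & X\text{ or }Y=0,\infty & X\text{ or }Y=1 & E_0,\ E_\infty & E_1\\ \hline
d_D & 3 & 4 & 6 & 12 & 6
\end{array}
$$
Let $\gamma_D$ be a small loop around $D$, and let $K\subset\pi_1(Q)$ be the normal subgroup generated by the ten elements $\gamma_D^{d_D}$. The following is a case of the main theorem of~\cite{dm}, combined with Lemma~8.6.1 of~\cite{dmbook} (see also section~2 of~\cite{deraux}).

\begin{thm}\label{thm:dm}
The covering $\widetilde Q$ of $Q$ with fundamental group $K$ is biholomorphic to the complement in $\B^2$ of a locally finite union of complex geodesics. Its deck group $\Gamma_\mu=\pi_1(Q)/K$ acts as a cocompact lattice in $PU(2,1)$, with quotient $Q_{st}$.
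\end{thm}

\subsection{Unitary coefficients}

Let $\cL$ be a unitary local system of rank $r$ on the complement of a finite subset of $\P^1$, with no nonzero global section. Write the eigenvalues of its local monodromies as $e^{2\pi i\alpha}$, with $0\leq\alpha<1$. The numbers $\alpha$, counted with multiplicity, are the \emph{weights} of $\cL$. Let $w$ be their sum, and let $\ell$ be the number of nonzero weights.

We put $H(\cL)=H^1(\P^1,j_*\cL)$, where $j$ is the inclusion of the punctured sphere. This is a subspace of the cohomology of the punctured sphere, and the cup product gives it a Hermitian form. By~\cite{zucker}, it is the orthogonal sum of the space $H^{1,0}(\cL)$ of square integrable holomorphic $\cL$-valued $1$-forms, where the form is positive, and its antiholomorphic analogue $H^{0,1}(\cL)$, where the form is negative. As in the rank one case treated in~\cite{dm}, we have
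\begin{equation}\label{eq:hodge}
\dim H^{1,0}(\cL)=w-r,\qquad \dim H^{0,1}(\cL)=\ell-w-r.
\end{equation}

To see this, let $\mathcal E$ be the extension of $\cL\otimes\mathcal O$ generated near each puncture by the sections $z^{-\alpha}v$, where $z$ is a local coordinate and $v$ is a flat eigenvector of weight $\alpha$. It has degree $w$, and $H^{1,0}(\cL)=H^0(\mathcal E\otimes\Omega^1)$. A section of $\mathcal E^*$ has bounded subharmonic norm, so it is flat, hence zero. The first formula now follows from Riemann-Roch. The second is the first applied to $\overline{\cL}$.

We also need the basic properties of middle convolution, see sections~2.8 and~2.9 of~\cite{katz}, or~\cite{dr}. We write $[f^a]$ for the rank one local system spanned by the branches of $f^a$.

\begin{thm}\label{thm:katz}
Let $a\notin\Z$ and let $T\subset\C$ be finite. Let $\mathcal V$ be an irreducible local system on $\C\setminus T$, with nontrivial monodromy around at least two points of $T$. Then the local system on $\C\setminus T$ whose fiber at $x$ is
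$$H^1\bigl(\P^1,j_*(\mathcal V\otimes[(t-x)^a])\bigr)$$
is irreducible, and it determines $\mathcal V$ up to isomorphism.
\end{thm}

\section{Families of holomorphic maps}

Let $Q'\to Q$ be the unbranched covering of degree $16$ given by
$$X=x^4,\qquad Y=y^4.$$
We shall see that $K\subset\pi_1(Q')$, so that $\Gamma=\pi_1(Q')/K$ has index $16$ in $\Gamma_\mu$.

\begin{thm}\label{thm:main}
For every $N\geq 3$ there are a connected manifold $\cM_N$ and a continuous family of conjugacy classes of representations
$$\rho_V:\Gamma\to PU(N,1),\qquad V\in\cM_N,$$
with the following properties.
\begin{enumerate}[(i)]
\item Each $\rho_V$ has Zariski dense image.
\item Each $\rho_V$ admits an equivariant holomorphic map $F_V:\B^2\to\B^N$ of generic rank two.
\item Each conjugacy class occurs for only finitely many $V$.
\item The real dimension of $\cM_N$ is at least $2$. For $N\geq 12$ it is at least $\frac{3}{32}(N-12)^2$.
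\end{enumerate}
\end{thm}

\begin{rk}
\begin{enumerate}
\item The theorem passes to every subgroup of finite index of $\Gamma$, so it applies to smooth ball quotients. Indeed, $PU(N,1)$ is connected with trivial center. A Zariski dense representation therefore remains Zariski dense on a normal subgroup of finite index, and is determined by its restriction to that subgroup.
\item No $\rho_V$ factors through a fibration over an orbifold curve, even on a finite covering. Otherwise $F_V$ would descend to a bounded holomorphic map on each general fiber, and its rank would be at most one.
\end{enumerate}
\end{rk}

\subsection{A forgetful map on the covering}

Let $S=\{1,i,-1,-i\}$ and
$$
U=\{(x,y)\in(\P^1\setminus S)^2 : x\neq y\}.
$$
The inclusion $Q'\subset U$ is a forgetful map. Among the preimages of $X,Y,0,\infty,1$ under $t\mapsto t^4$, it retains only $x$, $y$ and the four points of $S$.

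We compactify $U$ by blowing up $\P^1\times\P^1$ at the points $(c,c)$, $c\in S$. Let $\delta$ be a small loop around the diagonal. Let $\xi_c$, $\eta_c$ and $\varepsilon_c$ be small loops around $x=c$, $y=c$ and the exceptional curve over $(c,c)$. We put
$$
G=\pi_1(U)\big/\langle\langle\,\delta^3,\ \xi_c^6,\ \eta_c^6,\ \varepsilon_c^6\ :\ c\in S\,\rangle\rangle .
$$

\begin{prop}\label{prop:forget}
We have $K\subset\pi_1(Q')$, and the inclusion $Q'\subset U$ induces a surjective homomorphism $\Gamma\to G$.
\end{prop}

\begin{proof}
The map $\pi_1(Q')\to\pi_1(U)$ is onto because $Q'$ is Zariski open in $U$. We must show that every lift of every loop $\gamma_D^{d_D}$ to $Q'$ is closed and has trivial image in $G$.

Below, $s$ runs once around a small circle centered at $0$. The constants $Y_0$ and $\lambda$ are different from $0$ and $1$, the numbers $y_0$ and $\lambda_0$ are arbitrary fourth roots of them, and $c,c'\in S$ are arbitrary. Up to the symmetries $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(1/x,1/y)$, there are five cases.
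$$
\begin{array}{c|c|c}
D & \gamma_D^{d_D}\text{ in the coordinates }(X,Y) & \text{its lifts }(x,y)\\ \hline
X=Y & (Y_0(1+s^3),\,Y_0) & (c\,y_0(1+s^3)^{1/4},\,y_0)\\
X=0 & (s^4,\,Y_0) & (cs,\,y_0)\\
X=1 & (1+s^6,\,Y_0) & (c(1+s^6)^{1/4},\,y_0)\\
E_0 & (s^{12},\,\lambda s^{12}) & (cs^3,\,\lambda_0s^3)\\
E_1 & (1+s^6,\,1+\lambda s^6) & (c(1+s^6)^{1/4},\,c'(1+\lambda s^6)^{1/4})
\end{array}
$$
All the lifts are closed. Their free homotopy classes in $U$ are as follows.

The first is $\delta^3$ if $c=1$, and it is trivial otherwise. The second is trivial, since $(0,y_0)\in U$. The third is $\xi_c^6$. The fourth bounds a disc that leaves $U$ only at $(0,0)$. There it meets the diagonal with multiplicity three, because $\lambda_0\neq c$, so its class is $\delta^3$. The fifth is $\varepsilon_c^6$ if $c=c'$. If $c\neq c'$, it is the product of the sixth powers of small loops around the two lines that cross at $(c,c')$.
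\end{proof}

The fourth case is the one that dictates the choice of $\mu$. The curves above $E_0$ are contracted to a point of the diagonal, so their weight $12/4$ has to be divisible by the order of $\delta$ in $G$.

\subsection{The period map}

We fix $a\in\{\frac16,\frac13\}$.

\begin{dfn}\label{dfn:adm}
Let $V$ be an irreducible unitary local system of rank $r$ on $\C\setminus S$, whose monodromy around $\infty$ is the scalar $e^{4\pi ia}$. Let $n$ be the number of its nonzero weights at the points of $S$. We call $V$ \emph{admissible} if $n>\max(r,3)$ and its weights $\alpha$ at the points of $S$ satisfy
\begin{gather}
6\alpha\in\Z,\qquad \alpha+a\notin\Z,\qquad \alpha+2a\notin\Z,\label{eq:div}\\
2ar+\textstyle\sum\alpha=r+1.\label{eq:sum}
\end{gather}
\end{dfn}

Let $V$ be admissible, and put $N=n-1$. For $x\in\P^1$, let $\ell_x(t)$ be a nonzero multiple of $t-x$, or a nonzero constant if $x=\infty$. For $(x,y)\in U$ we define
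$$
\cL_{x,y}=V\otimes[(\ell_x\ell_y)^a].
$$
This is a unitary local system on $\P^1\setminus(S\cup\{x,y\})$, with scalar monodromy $e^{2\pi ia}$ at $x$ and at $y$. It has $n+2r$ nonzero weights, whose sum is $r+1$. By~\eqref{eq:hodge},
$$
\dim H^{1,0}(\cL_{x,y})=1,\qquad \dim H^{0,1}(\cL_{x,y})=N.
$$
The positive lines in $H(\cL_{x,y})$ thus form a ball $\B^N$.

Locally on $U$ we can choose $\ell_x$ and $\ell_y$ holomorphically. The $\cL_{x,y}$ then form a local system on the total space of the family of punctured spheres, so the spaces $H(\cL_{x,y})$ form a local system on the base. A different choice multiplies $\ell_x\ell_y$ by a function of $(x,y)$ alone, which does not affect the projectivization. We obtain a flat bundle of balls over $U$, with monodromy
$$\rho_V:\pi_1(U)\to PU(N,1).$$
Over $U\cap\C^2$ we always take $\ell_x=t-x$ and $\ell_y=t-y$, and we call the resulting local system $W$.

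The lines $H^{1,0}(\cL_{x,y})$ give a section of the bundle of balls, which can be written down explicitly. By~\eqref{eq:hodge} and~\eqref{eq:sum}, the space $H^{1,0}(V)$ is spanned by a single form $\varphi$. Comparing orders at $x$, $y$, $\infty$ and the points of $S$ shows that $H^{1,0}(\cL_{x,y})$ is spanned by
$$
(\ell_x(t)\,\ell_y(t))^{-a}\,\varphi(t),
$$
tensored with a flat section of $[(\ell_x\ell_y)^a]$.

Let $u(x,y)$ be the class of this form. Its coordinates in a flat frame are integrals over compact twisted cycles, which can be kept fixed locally. So $u$ is holomorphic, and we get a $\rho_V$-equivariant holomorphic map from the universal covering of $U$ to $\B^N$. We call it the \emph{period map}. Over $U\cap\C^2$, differentiation under the integral sign gives the classical Euler-Poisson-Darboux equation
\begin{equation}\label{eq:epd}
(x-y)\,u_{xy}=a\,(u_x-u_y).
\end{equation}

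\subsection{Lifting to the ball}

\begin{lem}\label{lem:local}
The monodromy of $W$ along $\xi_c$, $\eta_c$ and $\varepsilon_c$ has order dividing $6$. Its monodromy along $\delta$ is diagonalizable with exactly two distinct eigenvalues, namely $1$ and a primitive cube root of unity.
\end{lem}

\begin{proof}
Each of these loops can be realized by a rigid rotation, through an angle $\theta\in[0,2\pi]$, of the punctures lying in a small disc $\Delta$ with center $c$. For $\xi_c$ or $\eta_c$, the disc contains one of the points $x,y$. For $\varepsilon_c$, it contains both. For $\delta$, we take $c=y\notin S$, and the disc again contains both. Let $k\in\{1,2\}$ be the number of points among $x,y$ that lie in $\Delta$.

On $\Delta$, the unitary local system $V$ is a direct sum of local systems $[(t-c)^\alpha]$, with $\alpha=0$ in the case of $\delta$. The monodromy of $\cL=\cL_{x,y}$ along $\partial\Delta$ has the eigenvalues $e^{2\pi i(\alpha+ka)}$. None of them is $1$, by~\eqref{eq:div} and the fact that $2a\notin\Z$. So $\cL$ has no cohomology on $\partial\Delta$, and the Mayer-Vietoris sequence gives a monodromy invariant splitting
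$$
H(\cL)=H^1(\Delta,j_*\cL)\oplus H^1(\P^1\setminus\Delta,j_*\cL).
$$

If $x\in\Delta$, then $(t-x)/(t-c)$ has a single-valued logarithm as a function of $x$ and of $t\notin\Delta$, and likewise for $y$. The family is therefore constant outside $\Delta$, and the monodromy is trivial on the second summand.

Inside $\Delta$ we substitute $t=c+e^{i\theta}s$, which keeps the punctures fixed. The function $(t-c)^\alpha(t-x)^a(t-y)^a$ becomes $e^{i(\alpha+ka)\theta}$ times a function of $s$ alone, up to a single-valued unit. Hence the monodromy acts on the corresponding part of the first summand by the scalar $e^{\pm2\pi i(\alpha+ka)}$. This is a sixth root of unity by~\eqref{eq:div}.

For $\delta$ the scalar is $e^{\pm4\pi ia}$, a primitive cube root of unity. In that case $\Delta$ contains two punctures, both with nontrivial scalar monodromy. The two summands then have dimensions $r$ and $n-r>0$.
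\end{proof}

Thus $\rho_V$ factors through $G$. By Proposition~\ref{prop:forget}, it defines a representation of $\Gamma$ with the same image, which we still denote by $\rho_V$. Since $K$ acts trivially, the period map induces a $\Gamma$-equivariant holomorphic map $\widetilde Q\to\B^N$.

This map is bounded. By Theorem~\ref{thm:dm} and the Riemann extension theorem, it extends holomorphically to $\B^2$. The extension takes its values in the open ball by the maximum principle. This is the map $F_V$.

\subsection{Rank and Zariski density}

Fix $y\in\C\setminus S$, and let $W_y$ be the restriction of $W$ to the line $x\in\C\setminus(S\cup\{y\})$. Theorem~\ref{thm:katz} applies to $\mathcal V=V\otimes[(t-y)^a]$, which has nontrivial monodromy at $y$ and at some point of $S$. So $W_y$ is irreducible and determines $V$. The same holds with $x$ and $y$ exchanged.

\begin{prop}\label{prop:properties}
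Let $V$ be admissible. Then $F_V$ has generic rank two, and $\rho_V$ has Zariski dense image. For the given value of $a$, there are only finitely many isomorphism classes of admissible $V'$ such that $\rho_{V'}$ is conjugate to $\rho_V$.
\end{prop}

\begin{proof}
We begin with the rank. The span of the values of a germ of $u(\cdot,y)$ is monodromy invariant, by analytic continuation. It is therefore the whole fiber of $W$, which has dimension $n\geq4$. In particular $u$ and $u_x$ are generically independent. By symmetry, so are $u$ and $u_y$.

Suppose that the rank is everywhere less than two. On some open set we then have $u_y=p\,u_x+q\,u$, with $p$ and $q$ holomorphic and $p$ nowhere zero. Differentiating in $x$ and using~\eqref{eq:epd}, we find that $u_{xx}$ is a combination of $u$ and $u_x$. So $u(\cdot,y)$ stays in a fixed plane, which is a contradiction.

Next, let $Z$ be the real Zariski closure of the image of $\rho_V$. By a theorem of Chen and Greenberg~\cite[\S4]{cg}, a subgroup of $PU(N,1)$ that preserves no point of the closed ball and no proper totally geodesic submanifold is discrete or dense.

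By irreducibility, $Z$ preserves no point of the closed ball. It also preserves no totally geodesic submanifold contained in a proper complex subball. The only other proper totally geodesic submanifolds are the real hyperbolic $N$-spaces. If $Z$ preserved one of them, then $\rho_V(\delta)$, which has finite order, would be represented by a real matrix with eigenvalue $1$. By Lemma~\ref{lem:local}, its only other eigenvalue would be a primitive cube root of unity. This is impossible for a real matrix.

Finally, $Z$ is closed and has finitely many components. If it were discrete, it would be finite and would fix a point. Hence $Z=PU(N,1)$.

For the last assertion, suppose that $\rho_{V'}$ and $\rho_V$ are conjugate on $\Gamma$. They are then conjugate on $\pi_1(U)$, since $\Gamma\to G$ is onto. So $W'_y\simeq W_y\otimes\chi$ for some rank one local system $\chi$ on $\C\setminus(S\cup\{y\})$. Lemma~\ref{lem:local} gives $\chi^6=1$, which leaves finitely many possibilities for $\chi$. Each of them determines $V'$.
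\end{proof}

\subsection{Combinatorial check}\label{sec:check}

It remains to find admissible local systems that have moduli.

A \emph{type} $\tau$ of rank $r$ assigns a multiset of $r$ weights to each point of $S$. Types are added by taking unions of multisets. Let $\cM(\tau)$ be the set of isomorphism classes of irreducible unitary local systems on $\C\setminus S$ with these weights and with monodromy $e^{4\pi ia}$ at $\infty$. For types $\tau,\tau'$ of ranks $r,r'$, we put
$$
e(\tau,\tau')=\sum_{c\in S}\ \sum_{\alpha\in\tau_c,\ \alpha'\in\tau'_c}\{\alpha-\alpha'\}\ -\ rr',
$$
where $\{\cdot\}$ denotes the fractional part. This is additive in each variable.

We use the following standard facts on parabolic bundles, see~\cite{ms}, \cite{biquard} and~\cite{by}.
\begin{itemize}
\item $\cM(\tau)$ is the moduli space of stable parabolic bundles of type $\tau$ and parabolic degree zero. When it is nonempty, it is a connected manifold of real dimension $2e(\tau,\tau)+2$.
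\item Semistable parabolic bundles of degree zero form an abelian category, whose simple objects are the stable ones. Those of a given type form an irreducible stack.
\item Let $E$ and $E'$ be non-isomorphic stable parabolic bundles of degree zero, of types $\tau$ and $\tau'$. By Riemann-Roch, the two groups of parabolic extensions between them have dimensions $e(\tau,\tau')$ and $e(\tau',\tau)$.
\end{itemize}
The next lemma is a familiar argument from the theory of stable bundles.

\begin{lem}\label{lem:glue}
Let $\tau\neq\tau'$ be types with $\cM(\tau)$ and $\cM(\tau')$ nonempty. If $e(\tau,\tau')>0$ and $e(\tau',\tau)>0$, then $\cM(\tau+\tau')$ is nonempty.
\end{lem}

\begin{proof}
Suppose that every semistable bundle of type $\tau+\tau'$ has a proper nonzero subbundle of parabolic degree zero. There are finitely many possible types for such a subbundle.

Having a degree zero subbundle of a given type is a closed condition among semistable bundles. Indeed, a limit of such subbundles exists by properness of the Quot scheme. If the limit were not saturated, or met the flags in larger dimensions, its saturation would have positive parabolic degree.

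By irreducibility of the stack, a single type $\sigma$ therefore occurs in all semistable bundles of type $\tau+\tau'$. Now let $E$ and $E'$ be stable, of types $\tau$ and $\tau'$. There is a nonsplit extension of $E'$ by $E$, and its only proper nonzero subbundle of degree zero is $E$. So $\sigma=\tau$. A nonsplit extension in the other direction gives $\sigma=\tau'$, which is a contradiction.
\end{proof}

We now take $a=\frac16$. Condition~\eqref{eq:div} allows the weights $0,\frac16,\frac26,\frac36$. Consider the following five types of rank one:
\begin{gather*}
H=(3,3,3,1)/6,\qquad A=(0,0,2,2)/6,\qquad B=(2,2,0,0)/6,\\
C=(1,1,1,1)/6,\qquad D=(1,1,0,2)/6.
\end{gather*}
The quantity $2a+\sum\alpha$ equals $2$ for $H$, and $1$ for the other four. So each of them is the type of a local system. Moreover, any sum of them in which $H$ occurs exactly once satisfies~\eqref{eq:sum}.

The table gives $e(\tau,\tau')$, with $\tau$ indexing the rows, together with the number $n$ of nonzero weights.
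$$
\begin{array}{c|rrrrr|c}
 & H & A & B & C & D & n\\ \hline
H & -1 & 1 & 0 & 0 & 1 & 4\\
A & 1 & -1 & 1 & 1 & 1 & 2\\
B & 2 & 1 & -1 & 1 & 0 & 2\\
C & 1 & 1 & 1 & -1 & 0 & 4\\
D & 1 & 0 & 1 & 0 & -1 & 3
\end{array}
$$

Put $\tau_k=H+k(A+B+C)$ for $k\geq0$. From the table we compute
$$
\begin{array}{c|c|c|c}
\tau & \tau' & e(\tau,\tau') & e(\tau',\tau)\\ \hline
\tau_k & A & k+1 & k+1\\
\tau_k+A & B & k+1 & k+3\\
\tau_k+A & C & k+1 & k+2\\
\tau_k+A+B & C & k+2 & k+3
\end{array}
$$
By Lemma~\ref{lem:glue} and induction on $k$, the space $\cM(\tau)$ is nonempty for
$$
\tau=\tau_k,\qquad \tau_k+A,\qquad \tau_k+A+B,\qquad \tau_k+A+C.
$$
These types have $n=8k+4$, $8k+6$, $8k+8$ and $8k+10$ respectively. Each of them satisfies $e(\tau,D)\geq1$ and $e(D,\tau)\geq1$. So $\cM(\tau+D)$ is nonempty as well, and adding $D$ raises $n$ by $3$.

Every $n\geq 6$ is thus attained by a type $\tau$ obtained from $H$ by at least one application of Lemma~\ref{lem:glue}. Each rank one summand has at least two nonzero weights, so $n>r$, and all members of $\cM(\tau)$ are admissible.

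Each application of the lemma, with $\tau'$ of rank one, increases $e(\tau,\tau)$ by
$$e(\tau,\tau')+e(\tau',\tau)-1\geq1.$$
Since $e(H,H)=-1$, we get $\dim\cM(\tau)\geq2$. We also have $e(\tau_k,\tau_k)=3k^2+5k-1$. The eight types built from $\tau_k$ have $N=n-1\leq 8k+12$, so for $N\geq12$ they satisfy
$$
\dim\cM(\tau)\geq 6k^2+10k\geq\tfrac{3}{32}(N-12)^2.
$$

We set $\cM_N=\cM(\tau)$. The spaces $H(\cL_{x,y})$ have constant dimension on $\cM(\tau)$, so their monodromy varies continuously with $V$. Together with Proposition~\ref{prop:properties}, this proves Theorem~\ref{thm:main} for $N\geq5$.

\subsection{An example}\label{sec:example}

The cases $N=3$ and $N=4$ come from one explicit group of rank two. Let $\zeta=e^{\pi i/3}$ and
$$
g_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
g_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
g_3=\begin{pmatrix}0&\zeta^{-2}\\ \zeta^{2}&0\end{pmatrix},\quad
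g_4=e^{-4\pi ia}\begin{pmatrix}\zeta^{-2}&0\\0&-\zeta^{2}\end{pmatrix}.
$$
Then $g_1g_2g_3g_4=e^{-4\pi ia}$, and $g_1,g_2$ have no common eigenvector. So these matrices define an irreducible unitary local system $V_0$ on $\C\setminus S$, with monodromy $e^{4\pi ia}$ at $\infty$. Its weights at each of the first three points are $0$ and $\frac12$.

If $a=\frac13$, the weights of $g_4$ are $0$ and $\frac16$. Condition~\eqref{eq:div} holds, and~\eqref{eq:sum} reads $\frac43+\frac32+\frac16=3$. Here $n=4$.

If $a=\frac16$, the weights of $g_4$ are $\frac13$ and $\frac12$. Condition~\eqref{eq:div} holds, and~\eqref{eq:sum} reads $\frac23+\frac32+\frac56=3$. Here $n=5$.

In both cases the type $\tau$ of $V_0$ has two distinct weights at each of the four points. So $e(\tau,\tau)=4-4=0$, and $\cM(\tau)$ is a real surface. We take these two surfaces as $\cM_3$ and $\cM_4$. This completes the proof of Theorem~\ref{thm:main}.

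\section{Maps to non-compact ball quotients}

Only countably many of the representations $\rho_V$ can be defined over a number field, by part~(iii) of Theorem~\ref{thm:main}. Some of these give maps between ball quotients in the usual sense.

\begin{cor}
For $N=3$ and $N=4$, there is a generically finite holomorphic map from a smooth compact $2$-dimensional ball quotient to a smooth $N$-dimensional ball quotient of finite volume, with the following properties. Its monodromy is Zariski dense in $PU(N,1)$ and is not locally rigid. It lies in a two-parameter family of representations that all admit equivariant holomorphic maps of generic rank two.
\end{cor}

\begin{proof}
Take $V=V_0$ as in section~\ref{sec:example}. The matrices $g_i$ and the scalar $e^{2\pi ia}$ are defined over the Eisenstein integers $\Z[\zeta]$. So $\cL_{x,y}$, with its unitary structure, is the complexification of a local system of Hermitian $\Z[\zeta]$-modules. Its integral cohomology gives a monodromy invariant $\Z[\zeta]$-lattice in $W$, on which a real multiple of the Hermitian form takes values in $\mathbb Q(\zeta)$.

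Since $\pi_1(U\cap\C^2)\to\pi_1(U)$ is onto, the image of $\rho_{V_0}$ lies in the projective unitary group $\Lambda$ of this lattice. This is an arithmetic lattice in $PU(N,1)$. Choose a torsion-free subgroup $\Lambda_1\subset\Lambda$ of finite index, and a torsion-free subgroup $\Gamma_1\subset\rho_{V_0}^{-1}(\Lambda_1)$ of finite index. Then $F_{V_0}$ descends to a map $\Gamma_1\backslash\B^2\to\Lambda_1\backslash\B^N$, and Theorem~\ref{thm:main} gives the rest.
\end{proof}

\begin{rk}\label{rk:contract}
The forgetful map sends the curves above $E_0$ to the point $(0,0)$, where the period map extends holomorphically after extracting a cube root of $x-y$. So $F_V$ is constant on each complex geodesic of $\B^2$ that lies over $E_0$. In particular, $F_V$ is neither proper nor an immersion. Our construction does not decide whether equivariant holomorphic immersions can have moduli, and it leaves the equidimensional case $N=2$ open.
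\end{rk}

\end{document}
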